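# Five conjugates of a soluble subgroup: a proof of Vdovin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every soluble subgroup of a finite group $G$ has five conjugates whose intersection lies in the soluble radical of $G$. This is best possible, and it answers both parts of Problem 17.41 of the Kourovka Notebook. We also consider the conjecture of Anagnostopoulou-Merkouri and Burness that the same holds for five unrelated soluble subgroups. We prove it when finitely many simple groups are excluded as socle factors, and we prove it for all groups with an absolute constant in place of five.

## 1. Introduction

For a core-free subgroup $H$ of a finite group $G$, the *base size* $b(G,H)$ is the least number of conjugates of $H$ with trivial intersection. Suppose that $H$ is soluble and that the soluble radical $\operatorname{Rad}(G)$ is trivial. Problem 17.41 of the Kourovka Notebook [Kou] asks:

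- (a) Is $b(G,H)\le 7$? This is attributed to Babai, Goodman and Pyber; compare [BGP, Conjecture 6.6].
- (b) Is $b(G,H)\le 5$? This is Vdovin's conjecture.

Five conjugates are needed for $S_4\wr S_2<S_8$.

Anagnostopoulou-Merkouri and Burness [AB] define $R_{\rm sol}(G)$ to be the least $k$ such that any $k$ soluble subgroups have conjugates with trivial intersection. They conjecture that $R_{\rm sol}(G)\le5$ whenever $\operatorname{Rad}(G)=1$.

**Previous results.** Burness [Bu4] proved (b) when $H$ is a maximal subgroup, building on Seress [Se]. Vdovin [V] reduced (b) to a stronger statement about almost simple groups. That statement is known for alternating socle [Ba1], sporadic socle [Bu5] and socle $\mathrm{PSL}_n(q)$ [Ba2]. Baykalov's thesis [Ba3] also treats unitary and symplectic groups, and work on orthogonal groups is announced in [Ba2]. For exceptional groups, [Bu3] gives five conjugates for subgroups outside certain parabolic subgroups of $E_6(q)$ and $E_7(q)$.

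Zheng [Zh] recently found the optimal exponent in the related inequality $|G:\operatorname{Rad}(G)|\le |G:H|^c$, and records both (a) and (b) as conjectures. For unrelated subgroups, [AB] proves $R_{\rm sol}(G)\le3$ for almost simple sporadic groups.

**Theorem A.** *Let $H$ be a soluble subgroup of a finite group $G$. Then there are $x_1,\dots,x_4\in G$ such that*
$$H\cap H^{x_1}\cap H^{x_2}\cap H^{x_3}\cap H^{x_4}\le \operatorname{Rad}(G).$$

**Theorem B.** *There are a finite set $\mathcal E$ of simple groups and a constant $c$ with the following properties.*

1. *If $T\notin\mathcal E$ is a nonabelian finite simple group, then any four soluble subgroups of $\operatorname{Aut}(T)$ have $T$-conjugates with trivial intersection.*
2. *If $\operatorname{Rad}(G)=1$ and no simple factor of the socle of $G$ lies in $\mathcal E$, then $R_{\rm sol}(G)\le5$.*
3. *If $\operatorname{Rad}(G)=1$, then $R_{\rm sol}(G)\le c$.*

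The number four in (1) is best possible, as Borel subgroups of $\mathrm{P\Gamma L}_2(q)$ show when $q$ is not prime. We do not determine $\mathcal E$, so the conjecture of [AB] is not proved in full.

**The main idea.** Let $H$ normalise a parabolic subgroup and contain its unipotent radical $U$. Suppose that $K=H\cap H^g$ meets $U$ trivially. Then for $u_1,u_2,u_3\in U$,
$$H\cap H^g\cap H^{gu_1}\cap H^{gu_2}\cap H^{gu_3}=C_K(u_1,u_2,u_3).$$
Seress proved that an irreducible soluble linear group has a base of three vectors, and we use this to make the centraliser trivial. The argument is uniform in the rank and the field.

The results we quote depend on the classification of finite simple groups. No new computation is needed, and we do not use [Ba3].

## 2. Quoted results and the reduction

Let $T$ be a nonabelian simple group. For soluble $A_1,\dots,A_k\le\operatorname{Aut}(T)$, let $\rho(A_1,\dots,A_k)$ be the number of regular orbits of $\bigcap_i TA_i$ on $\prod_i TA_i/A_i$. Put $\rho_5(H)=\rho(H,H,H,H,H)$. Our main task is the following.

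**Theorem 2.1.** *For every nonabelian finite simple group $T$ and every soluble $H\le \operatorname{Aut}(T)$, we have $\rho_5(H)\ge5$.*

We use these known results.

**(K1)** [Se, Theorem 1.1] An irreducible soluble subgroup of $\mathrm{GL}_d(p)$ has three vectors with trivial joint stabiliser.

**(K2)** [Se, Theorem 1.2] The domain of a soluble permutation group has a colouring with at most five colours that is preserved only by the identity.

**(K3)** [Ba1], [Bu5], [Ba2, Theorem 1.1] Theorem 2.1 holds if $T$ is alternating, sporadic or $\mathrm{PSL}_n(q)$.

In (K4) and (K5), $G$ is almost simple with socle $T$ not isomorphic to a group in (K3), and $M$ is a core-free maximal subgroup of $G$.

**(K4)** [Bu4, Theorem 2] If $M$ is soluble, then $b(G,M)\le4$, unless $T=\mathrm{PSU}_5(2)$ and $M$ is parabolic.

**(K5)** [Bu1], [Bu3, Theorem 1] Suppose that $M$ is insoluble and $b(G,M)>5$. Then either $(T,M)$ is one of $(E_7(q),P_7)$, $(E_6(q),P_1)$, $(E_6(q),P_6)$, or the action on $G/M$ is standard.

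Here *standard* means the following. The group $T$ can be identified with a unitary, symplectic or orthogonal group on a nondegenerate space $V$, of dimension at least $3$, $4$ or $5$ respectively. Under this identification, either $M$ is parabolic, or $G$ is induced by semisimilarities of $V$ and $M$ is the stabiliser of one of these objects:

- (i) a nonsingular point, where $V$ is orthogonal in characteristic $2$;
- (ii) a quadratic form polarising to the given form, where $V$ is symplectic in characteristic $2$;
- (iii) a proper nonzero nondegenerate subspace.

A *point* of a vector space means a one-dimensional subspace. We allow orthogonal spaces of dimension $5$ and $6$ to account for the exceptional isomorphisms.

The next lemma is Vdovin's reduction [V], extended to unrelated subgroups.

**Lemma 2.2.** *Let $\operatorname{Rad}(G)=1$, let $N=T_1\times\dots\times T_m$ be the socle of $G$, and let $H_1,\dots,H_k\le G$ be soluble. Let $A_{ij}\le\operatorname{Aut}(T_j)$ be the group induced by $N_{H_i}(T_j)$. If $\rho(A_{1j},\dots,A_{kj})\ge5$ for all $j$, then $\bigcap_i H_i^{n_i}=1$ for some $n_i\in N$.*

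*Proof.* Let $\Omega_{ij}$ be the set of right cosets of $A_{ij}\cap T_j$ in $T_j$. On $\bigsqcup_j\Omega_{ij}$, let $N$ act by right multiplication through its projections, and let $H_i$ act by conjugation. These actions agree on $H_i\cap N$ and define an action of $NH_i$. The normaliser of $T_j$ acts on $\Omega_{ij}$ as $T_jA_{ij}$ acts on the cosets of $A_{ij}$.

Thus $G_0=\bigcap_iNH_i$ acts on $\bigsqcup_j\Delta_j$, where $\Delta_j=\prod_i\Omega_{ij}$. It induces a soluble group on the indices $j$. Choose a colouring $\chi$ of the indices as in (K2).

For each orbit of indices, the hypothesis gives five distinct $G_0$-orbits $O_1,\dots,O_5$ lying over it, such that the stabiliser of any element of $O_a\cap\Delta_j$ centralises $T_j$. Choose $\omega_j\in O_{\chi(j)}\cap\Delta_j$. Let the $j$th coordinate of $n_i\in N$ represent the $i$th entry of $\omega_j$.

An element of $\bigcap_iH_i^{n_i}$ lies in $G_0$ and permutes the $\omega_j$, so it preserves $\chi$. It therefore fixes every $\omega_j$, and lies in $C_G(N)=1$. ∎

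**Lemma 2.3.** *Let $H\le\operatorname{Aut}(T)$ be soluble and put $G=TH$.*

- (a) *If $H\le H^*\le\operatorname{Aut}(T)$ with $H^*$ soluble, then $\rho_5(H)\ge\rho_5(H^*)$.*
- (b) *If $b(G,H)\le4$, then $\rho_5(H)\ge5$.*
- (c) *Let $H<M<G$. If four elements of $G/M$ have trivial joint stabiliser in $H$, then $\rho_5(H)\ge16$. This applies in particular if $b(G,M)\le5$.*
- (d) *Let $U\trianglelefteq H$ and $K=H\cap H^g$, where $g\in G$ and $K\cap U=1$. Then $\rho_5(H)$ is at least the number of regular orbits of $K$ on $U^3$ under conjugation.*

*Proof.* (a) Lift representatives of the regular orbits along the surjection $TH/H\to TH^*/H^*$.

(b) Append to a base of length four any of the $|G:H|\ge5$ cosets.

(c) Let $\alpha\in G/H$ have stabiliser $H$, and append to it any preimages of the four elements. The resulting $|M:H|^4$ tuples lie in distinct regular orbits.

(d) Let $\beta=\alpha^g$. Then $U$ acts regularly on $\beta^U$, and $(\beta^u)^x=\beta^{u^x}$ for $x\in K=G_{\alpha\beta}$. Now consider the tuples $(\alpha,\beta,\beta^{u_1},\beta^{u_2},\beta^{u_3})$. ∎

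## 3. Soluble linear groups

Vector spaces in this section are finite, of characteristic $p$. The *rank* of $x\in\mathrm{GL}(V)$ means $\dim[V,x]$. If $N$ is soluble and $O_p(N)=1$, then its Fitting subgroup $F(N)$ is a $p'$-group containing its own centraliser.

**Lemma 3.1.** *Let $L$ be soluble and let $E\neq0$ be an $\mathbb F_pL$-module. Let $W$ be a quotient of $E$ that is the direct sum of one copy of each irreducible quotient of $E$. Call a triple in $W^3$ good if its stabiliser is $C_L(W)$ and its entries generate the module $W$.*

- (a) *A normal $p'$-subgroup of $L$ that acts trivially on $W$ acts trivially on $E$.*
- (b) *There are at least five $L$-orbits of good triples.*

*Proof.* (a) For a normal $p'$-subgroup $R$ we have $E=C_E(R)\oplus[E,R]$. If $[E,R]\ne0$, then $R$ acts nontrivially on each of its irreducible quotients.

(b) By (K1), each irreducible summand of $W$ has a nonzero triple whose stabiliser acts trivially on that summand. The sum of these triples is good, because the summands are pairwise nonisomorphic.

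The group $\mathrm{SL}_3(p)$ acts on $W^3=W\otimes\mathbb F_p^3$. It commutes with $L$ and preserves the set of good triples. If there were at most four orbits of good triples, this perfect group would preserve each of them. The permutations of such an orbit that commute with $L$ form a group isomorphic to $L/C_L(W)$, which is soluble. So $\mathrm{SL}_3(p)$ would fix a good triple. But it fixes only the zero triple. ∎

**Corollary 3.2.** *If $L\le\mathrm{GL}(V)$ is soluble and $O_p(L)=1$, then some three vectors have trivial joint stabiliser in $L$.*

*Proof.* Take $E=V$, viewed over $\mathbb F_p$. By (a), $C_L(W)$ has trivial Fitting subgroup, so it is trivial. Lift a good triple to $V^3$. ∎

The next lemma is standard; compare [MW].

**Lemma 3.3.** *Let $N\le\mathrm{GL}(V)$ be soluble with $O_p(N)=1$, and suppose that every abelian normal subgroup of $N$ acts homogeneously. Then every nonidentity element of $N$ has rank at least $\frac14\dim V$.*

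*Proof.* Abelian normal subgroups are cyclic, and their nonidentity elements fix no nonzero vector. By P. Hall's theorem, each Sylow subgroup of $F=F(N)$ is a central product of an extraspecial or trivial group with a cyclic, dihedral, semidihedral or generalised quaternion group. Hence an element $a\in F$ of prime order is either central in $F$, or conjugate to $az$ for some $1\ne z\in Z(F)$. In the latter case $C_V(a)\cap C_V(az)=0$.

So every nonidentity element of $F$ has rank at least $\frac12\dim V$. If $x\notin F$, then $[x,b]\neq1$ for some $b\in F$, and the rank of $[x,b]$ is at most twice that of $x$. ∎

We shall also use the following observation. If $x$ cyclically permutes the $\ell\ge2$ summands, each of dimension $d$, of a direct sum $Y$, then
$$\dim[Y,x]\ge(\ell-1)d\ge\tfrac12\dim Y.\tag{1}$$

**Lemma 3.4.** *Let $N\le\mathrm{SL}(V)$ be soluble, with $O_p(N)=1$ and $\dim V\ge3$. Then some point of $V$ is not the centre of a transvection in $N$.*

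*Proof.* Suppose that each point $\langle v\rangle$ is the centre of a transvection $t_v\in N$. Put $F=F(N)$. Some commutator $[t_v,b]$ with $b\in F$ is nontrivial, and it has rank at most $2$. So there are subgroups $1\ne E\le F$ with $C_V(E)\ne0$. Choose one with $\dim C_V(E)$ least. We have $V=[V,E]\oplus C_V(E)$.

Take nonzero $y\in[V,E]$ and $z\in C_V(E)$, and take $a\in E$ moving $y$. Put $v=y+z$. Then $\langle v^a\rangle\neq\langle v\rangle$, so $b=[t_v,a]$ is a nonidentity element of $F$. It is semisimple of determinant $1$, so its rank is not $1$. Hence $[V,b]=\langle v,v^a\rangle$, and
$$[V,\langle E,b\rangle]=[V,E]\oplus\langle z\rangle.$$
Minimality now forces $C_V(E)=\langle z\rangle$.

The group $E$ normalises the $p$-group of transvections with centre $\langle z\rangle$. So $[t_z,E]$ is a $p$-subgroup of $F$, and is trivial. Thus $t_z$ preserves the hyperplane $[V,E]$. Since this hyperplane does not contain $z$, it is fixed pointwise by $t_z$. But $t_z$ also fixes $z$, a contradiction. ∎

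For a singular point $\langle v\rangle$ of an orthogonal space $(V,Q)$, let $U_v$ be the unipotent radical of its stabiliser in $\Omega(V)$. Each $1\neq x\in U_v$ is an Eichler transformation, so it has rank $2$ and $v\in[V,x]$.

**Lemma 3.5.** *Let $N\le\Omega(V)=\Omega_{10}^+(q)$ be soluble with $O_p(N)=1$. Then $N\cap U_v=1$ for some singular point $\langle v\rangle$.*

*Proof.* Suppose not, and choose $1\ne x_v\in N\cap U_v$ for every singular point. Replace $N$ by the normal subgroup generated by all the $N\cap U_v$.

Suppose that $V=Y_1\oplus Y_2$ with both summands $N$-invariant, and that $v=y_1+y_2$ is singular with $0\neq y_i\in Y_i$. Then $[V,x_v]=\langle y_1\rangle\oplus\langle y_2\rangle$. So $x_v$ induces on $Y_2$ a transvection with centre $\langle y_2\rangle$. This has two consequences.

*(α) No proper nonzero nondegenerate subspace is $N$-invariant.* Otherwise write $V=Y_1\perp Y_2$ with $Y_1\neq 0$ and $\dim Y_2\ge5$, and fix a nonsingular $y_1\in Y_1$. Every $y_2\in Y_2$ with $Q(y_2)=-Q(y_1)$ spans the centre of a transvection induced by $N$. If $p$ is odd, this is impossible, since $\mathrm O(Y_2)$ has no transvections. If $p=2$, then $N$ induces every reflection of $Y_2$, and these generate the insoluble group $\mathrm O(Y_2)$.

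*(β) $V$ is not the direct sum of two $N$-invariant totally singular subspaces.* Otherwise $N$ acts faithfully on $Y_2$, with determinant $1$. Given $y_2\ne0$, choose $0\ne y_1\in Y_1\cap y_2^\perp$. This shows that every point of $Y_2$ is the centre of a transvection, contrary to Lemma 3.4.

By Lemma 3.3, some abelian normal subgroup of $N$ has at least two homogeneous components. Each component is either nondegenerate, or totally singular and paired with its dual component to give a nondegenerate sum. By (α), all components have the same dimension $d$.

If $d\ge3$, then by (1) the generators of $N$ fix every component. This contradicts (α) or (β).

So $d\le2$. By (1), each $[V,x_v]$ lies in a sum of components of total dimension at most $4$. In a basis adapted to the components, every singular vector therefore has at most four nonzero coordinates. But a totally singular $5$-space projects onto some five coordinates, a contradiction. ∎

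## 4. The parabolic case

In this section $T$ is a unitary, symplectic or orthogonal group not covered by (K3), or is $E_6(q)$ or $E_7(q)$. Write $q=p^f$. Let $\mathcal A=\operatorname{Aut}(T)$, except that $\mathcal A=\mathrm{P\Gamma Sp}_4(q)$ if $T=\mathrm{Sp}_4(2^f)$. Let $\widehat T$ be the group of inner-diagonal automorphisms. The index $|\widehat T:T|$ is prime to $p$.

Let $P$ be a proper parabolic subgroup of $T$, and put $U=O_p(P)$. We need two facts.

**(P1)** $C_{\mathcal A}(U)\le U$. See [GLS, Theorem 2.6.5].

**(P2)** There is a cyclic $p'$-subgroup $Z\le\widehat T$ such that $UZ\trianglelefteq N_{\mathcal A}(P)$ and $UZ/U$ is central in $N_{\widehat T}(P)/U$. Moreover, the kernel of the action of $N_{\mathcal A}(P)/N_{\widehat T}(P)$ on $UZ/U$ embeds in $S_3$.

To prove (P2), take $P=P_J$ standard, where $J$ is a proper subset of the simple roots of the ambient adjoint algebraic group. Let $\lambda$ be the cocharacter pairing to $0$ with the roots in $J$ and to $1$ with the other simple roots. Put $Z=\lambda(\mathbb F_q^\times)$, which is cyclic of order $q-1$.

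The group $Z$ is central in the Levi subgroup, and is centralised by the standard graph automorphisms preserving $J$. The standard field automorphism $\varphi$ acts on $Z$ as the $p$th power map, which has order $f$. So for untwisted $T$, the kernel in (P2) is a group of diagram symmetries. For twisted $T$, it is generated by $\varphi^f$ and has order $2$.

**Proposition 4.1.** *Let $S\le N_{\mathcal A}(P)$ be soluble with $O_p(S\cap T)=U$. If $K\le S$ and $K\cap U=1$, then $K$ has at least five regular orbits on $U^3$.*

*Proof.* Put $S_0=S\cap\widehat T$, so that $O_p(S_0)=U$. Replacing $S$ by $SZ$ preserves this equality, so assume that $Z\le S$.

Apply Lemma 3.1 to $S/U$ acting on $U/\Phi(U)$. Write $W=U/D$ and $C=C_S(W)$. By Lemma 3.1(a), coprime action and (P1), we have $O_{p'}(C/U)=1$. Hence $(C\cap S_0)/U$ has trivial Fitting subgroup, and $C\cap S_0=U$. It follows that $[C,Z]\le U$. By (P2), $C/U$ embeds in $S_3$, and therefore so does $K\cap C$.

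Let $K_1=C_{K\cap C}(D)$. This group acts faithfully on $U$ by (P1), and acts trivially on $D$ and on $U/D$. So it is a $p$-group, of order $1$ or $p$.

Fix an $S$-orbit of good triples. If $K_1\ne1$, then $C_U(K_1)/D$ is a proper subspace of $W$. A good triple generates the module $W$, so the orbit contains a triple $w$ with an entry outside this subspace. If $K_1=1$, take any $w$ in the orbit.

There are $|D|^3$ lifts of $w$ to $U^3$, and the stabiliser in $K$ of each lift lies in $K\cap C$. If $K_1\neq 1$, it fixes no lift. Any other subgroup $X\le K\cap C$ of prime order fixes at most $|C_D(X)|^3\le|D|^3/8$ lifts. There are at most four such subgroups, so some lift has trivial stabiliser in $K$.

Distinct $S$-orbits of good triples give distinct $K$-orbits on $U^3$. Lemma 3.1(b) completes the proof. ∎

**Proposition 4.2.** *Let $H\le\mathcal A$ be maximal among the soluble subgroups of $\operatorname{Aut}(T)$. If $O_p(H\cap T)\ne1$, then $\rho_5(H)\ge5$.*

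*Proof.* Put $G=TH$ and $U=O_p(H\cap T)$. By the Borel–Tits theorem [GLS, §3.1], $H$ normalises a proper parabolic subgroup $P$ with $U\le O_p(P)$. Maximality gives $O_p(P)\le H$, so $U=O_p(P)$.

By Proposition 4.1 and Lemma 2.3(d), we are done if
$$\text{some $T$-conjugate of $U$ meets $H$ trivially.}\tag{2}$$
This holds if $P$ is conjugate to its opposite parabolic subgroup. So assume that it is not. Then $T$ is $E_6(q)$, or $\mathrm P\Omega^+_{2m}(q)$ with $m\ge5$ odd.

Write $P=P_J$. Let $g\in T$ represent the longest element $w_0$ of the Weyl group, and put $J'=-w_0J\ne J$. The only nontrivial diagram symmetry is $-w_0$, and $H$ preserves $J$. Hence $G$ induces no diagram symmetry, and $H$ normalises every parabolic subgroup containing $P$.

We use Bourbaki's labelling. If $T=E_6(q)$ and $P\le P_i$ for some $2\le i\le5$, then (K5) and Lemma 2.3(c) apply. Also $P_1\cap P_6$ is conjugate to its opposite. So for $E_6(q)$ we may assume by symmetry that $P=P_1$. In type $D_m$ we may assume that $\alpha_{m-1}\in J$ and $\alpha_m\notin J$.

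In both cases $J\setminus J'$ consists of one root $\gamma$, namely $\alpha_6$ or $\alpha_{m-1}$. Let $A$ be the subgroup of the Levi subgroup $L_J$ generated by the root subgroups of the component containing $\gamma$. Comparing root subgroups shows that
$$Y=U^g\cap P$$
is the unipotent radical of the negative maximal parabolic subgroup of $A$ defined by $\gamma$.

Put $N=H\cap A$. Since $UN=H\cap UA\trianglelefteq H\cap T$, we have $O_p(N)=1$. If $N\cap Y^a=1$ for some $a\in A$, then $H\cap U^{ga}=1$ and (2) holds. In looking for such an $a$, we may pass freely through central $p'$-extensions and quotients of $A$.

For $E_6(q)$, the group $A$ has type $D_5$, and the conjugates of $Y$ correspond to the groups $U_v$. So Lemma 3.5 gives (2).

In type $D_m$, the group $A$ is a central quotient of $\mathrm{SL}_k(q)$ with $k\ge2$, and $\gamma$ is an end node. On the natural module or its dual, the conjugates of $Y$ are the groups of transvections with a given centre. So Lemma 3.4 gives (2) if $k\ge3$.

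**The case $k=2$.** Here $\alpha_{m-2}\notin J$. Put $P^*=P_{J\cup\{\alpha_m\}}$ and $U^*=O_p(P^*)$. This parabolic subgroup is proper, and $(P^*)^g$ is opposite to it. Let
$$L=N_G(P^*)\cap N_G((P^*)^g),\qquad H_L=H\cap L,\qquad K=H\cap H^g.$$
Then $H=U^*\rtimes H_L$ and $K\le H_L$. Also $U=U^*X$, where $X$ is the root subgroup of $\alpha_m$. The group $A^g$ is generated by the root subgroups of $\pm\alpha_m$, and is normal in $L$.

If $q\le3$, then $HA^g$ is a soluble group larger than $H$, which is impossible. So $q\ge4$. We may assume that $N$ meets all $q+1$ Sylow $p$-subgroups of $A$ nontrivially. By Dickson's classification of the subgroups of $\mathrm{SL}_2(q)$, this forces $q$ to be even and $N$ to be dihedral of order $2(q+1)$. Such subgroups are self-normalising in $A$ and form one conjugacy class.

Let $R=N_{H_LA^g}(N^g)$. Then $R\cap A^g=N^g$, and the Frattini argument gives $RA^g=H_LA^g$. So $R$ is soluble. Also $K\le R$, because $N^g=H^g\cap A^g$. We have
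$$(R\cap T)/N^g\cong(H_L\cap T)/(H\cap A^g).\tag{3}$$

The group $(H_L\cap T)/X\cong(H\cap T)/U$ has no nontrivial normal $p$-subgroup. Its subgroup $(H\cap A^g)/X$ lies in the image of the coroot torus of $\alpha_m$. This torus is central in $L_J$, because $\alpha_m$ is orthogonal to $J$. So the right side of (3) is a quotient of $(H_L\cap T)/X$ by a central $p'$-subgroup, and it too has no nontrivial normal $p$-subgroup. Since $O_p(N^g)=1$, we obtain $O_p(R\cap T)=1$.

Now apply Proposition 4.1 to $P^*$, $S=U^*R$ and $K$. Lemma 2.3(d), applied with $U^*$, gives $\rho_5(H)\ge5$. ∎

## 5. The other standard actions

Let $V$ be a nondegenerate unitary, symplectic or orthogonal space over a field $\mathbb F$ of characteristic $p$. Let $B$ be its sesquilinear form, linear in the first variable, and let $Q$ be its quadratic form in the orthogonal case. In the other two cases "singular" means isotropic.

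Fix a generator $\zeta$ of $\mathbb F^\times$. A semilinear map is linear if its field automorphism fixes $\zeta$.

**Lemma 5.1.** *Suppose that $\dim V\ge2$, and that $\dim V\ge3$ in the orthogonal case. Any three vectors lie in the span of nonzero singular vectors $w_1,\dots,w_4$, not necessarily distinct, with $B(w_1,w_2)$ equal to any prescribed nonzero scalar.*

*Proof.* If $\dim V\le4$, put $Y=V$. Otherwise take a $3$-space containing the given vectors. It contains a nonzero singular vector $e$. Extend it to a $4$-space $Y\not\le e^\perp$.

In either case $Y$ contains a hyperbolic pair $w_1,w_2$. For $y\in Y\cap\langle w_1,w_2\rangle^\perp$, the vector $y+w_1+\mu w_2$ is singular for a suitable $\mu$. So $w_1,w_2$ extend to a basis of $Y$ consisting of singular vectors. Rescale $w_1$, and repeat vectors if necessary. ∎

**Proposition 5.2.** *Let $T$ and $V$ be as in the standard case of (K5). Let $H\le\operatorname{Aut}(T)$ be a soluble group induced by semisimilarities. Suppose that $O_p(H\cap T)=1$ and that $H$ fixes no nonzero totally singular subspace. If $H$ fixes an object of type (i), (ii) or (iii) whose stabiliser in $TH$ is insoluble, then $\rho_5(H)\ge5$.*

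*Proof.* By Lemma 2.3(c), it suffices to find four $T$-images of the object with trivial joint stabiliser in $H$.

**Type (i).** Let the point be $\langle e\rangle$, with $Q(e)=1$. Identify $H$ with the group of its preimages that fix $e$. These preserve $Q$ up to a field automorphism. By Corollary 3.2, there are vectors $x_1,x_2,x_3$ whose joint stabiliser $C$ in $H\cap\mathrm O(V)$ meets $\Omega(V)$ trivially. Thus $|C|\le2$.

The set $\Sigma=\{y:Q(y)=1,\ B(e,y)=\zeta\}$ is nonempty. If $y_0\in\Sigma$, then $y_0+s\in\Sigma$ for every singular $s\in\langle e,y_0\rangle^\perp$. The latter space is nondegenerate of dimension at least $4$, so it is spanned by singular vectors. Hence $\Sigma\cup\{e\}$ spans $V$. Choose $y\in\Sigma$, not fixed by $C$ if $C\neq1$.

Let $x_i'$ be the projection of $x_i$ to $\langle e,y\rangle^\perp$. Choose $\mu_i$ so that $y_i=x_i'+\mu_ie$ has $Q(y_i)=1$. The group $T$ is transitive on nonsingular points, so we may use $\langle y\rangle,\langle y_1\rangle,\langle y_2\rangle,\langle y_3\rangle$.

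Each of these points has a unique vector with $Q=1$. So an element $h\in H$ fixing the four points fixes $y,y_1,y_2,y_3$. Since $B(e,y)=\zeta$, it is linear. It therefore fixes each $x_i$ and lies in $C$. As it fixes $y$, it is trivial.

**Type (ii).** Identify $H$ with a group of semi-isometries of $B$ fixing the quadratic form $Q$. For $w\in V$, put
$$Q_w(x)=Q(x)+B(x,w)^2.$$
These forms are distinct, and $h\in H$ maps $Q_w$ to $Q_{w^h}$.

If $w\neq0$ and $Q(w)=0$, then a hyperbolic plane through $w$ remains hyperbolic for $Q_w$, and the two forms agree on its orthogonal complement. So $Q_w$ is a $T$-image of $Q$.

By Corollary 3.2, some three vectors have trivial joint stabiliser in $H\cap T$. Apply Lemma 5.1 to these vectors in $(V,Q)$, with $B(w_1,w_2)=\zeta$. An element of $H$ fixing all four forms $Q_{w_i}$ fixes each $w_i$. It is then linear and fixes the three vectors, so it is trivial.

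**Type (iii).** The stabiliser of an object of type (i) is always insoluble, so we may assume that $H$ fixes no such object. Let $\widehat H$ be the full preimage of $H$ in the semisimilarity group.

If $Y$ is an invariant subspace, the singular vectors of $Y\cap Y^\perp$ form an invariant totally singular subspace. Our assumptions then force $Y\cap Y^\perp=0$. Since $\widehat H$ contains $\mathbb F^\times$, it follows that $V$ is a completely reducible $\mathbb F_p\widehat H$-module.

Write $V=V_1\perp V_2$, where the $V_i$ are invariant and $1\le\dim V_1\le\dim V_2$. We may take $V_1$ as our object. By Corollary 3.2, each $V_i$ has three *base vectors*: any element of $\widehat H$ fixing them acts trivially on $V_i$. Apply Lemma 5.1 to the base vectors of $V_2$ to obtain $w_1,\dots,w_4\in V_2$.

For nonzero $a_1,\dots,a_4\in V_1$, put
$$\Gamma_i=\{x+B(x,a_i)w_i:x\in V_1\}.$$
Since $w_i$ is singular, $\Gamma_i$ is isometric to $V_1$. The isometries of $V_2$ realise all possible determinants, spinor norms and Dickson invariants. So Witt's lemma shows that $\Gamma_i$ is a $T$-image of $V_1$.

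First suppose that $\dim V_1\ge2$. Choose the $a_i$ as follows.

- If the base vectors of $V_1$ are linearly independent, let them be $a_1,a_2,a_3$, and put $a_4=a_1+a_2+a_3$.
- Otherwise, let $a_1,a_2$ span a $2$-space containing them, and put $a_3=a_1+a_2$ and $a_4=a_1+\zeta a_2$.

Let $h\in\widehat H$ fix every $\Gamma_i$. It fixes $\Gamma_i\cap V_1=a_i^\perp\cap V_1$, so it fixes every $\langle a_i\rangle$. With either choice of the $a_i$, a scalar multiple of $h$ fixes the base vectors of $V_1$. That multiple is trivial on $V_1$, and hence linear. Since it preserves each $\Gamma_i$, it fixes each $w_i$. So it is also trivial on $V_2$.

Finally suppose that $V_1=\langle a\rangle$. Arrange that $B(w_1,w_2)=\zeta B(a,a)$, and choose the $a_i$ so that $\Gamma_i=\langle a+w_i\rangle$. If $h\in\widehat H$ fixes every $\Gamma_i$, then a scalar multiple of $h$ fixes $a$ and every $w_i$. Its field automorphism fixes $B(w_1,w_2)/B(a,a)=\zeta$. So this multiple is linear, and again trivial. ∎

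## 6. Proof of Theorem A

We first prove Theorem 2.1. By Lemma 2.3(a) and (K3), we may assume that $H$ is maximal among the soluble subgroups of $\operatorname{Aut}(T)$, and that $T$ is not covered by (K3). Let $M$ be a maximal subgroup of $G=TH$ containing $H$. Then $M$ is core-free.

If $M$ is soluble, then $M=H$. Apply (K4) and Lemma 2.3(b), or Proposition 4.2 in the case of $\mathrm{PSU}_5(2)$.

Now let $M$ be insoluble. By Lemma 2.3(c), we may assume that $b(G,M)>5$, so (K5) applies. Thus $T$ is one of the groups of Section 4. Also $G\le\mathcal A$, because a proper parabolic subgroup of $\mathrm{Sp}_4(2^f)$ normalised by an element outside $\mathcal A$ is a Borel subgroup.

If $O_p(H\cap T)\ne1$, apply Proposition 4.2. Otherwise $H$ normalises no proper parabolic subgroup, since by maximality it would contain the unipotent radical. In particular, $M$ is not parabolic and $H$ fixes no nonzero totally singular subspace. Proposition 5.2 now applies. This proves Theorem 2.1.

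For Theorem A, pass to $G/\operatorname{Rad}(G)$ and apply Lemma 2.2 to five copies of the image of $H$. ∎

## 7. Proof of Theorem B

We first deduce (2) and (3) from (1). Each set $TA_i/A_i$ has at least five elements. So (1) gives $\rho(A_1,\dots,A_k)\ge5$ whenever $T\notin\mathcal E$ and $k\ge5$.

For any $T$, the sets $TA_i/A_i$ are faithful. We can therefore choose cosets in turn, at least halving the joint stabiliser each time until it is trivial. Hence $\rho(A_1,\dots,A_k)\ge5$ whenever $k\ge1+\log_2|\operatorname{Aut}(T)|$. Now apply Lemma 2.2.

To prove (1), we use the probabilistic method of [LSh] and [AB]. The following three cases cover all but finitely many simple groups.

### 7.1 Alternating groups of large degree

A soluble permutation group of degree $d$ has order less than $3^d$ [D].

Let $r$ be prime and $m\ge2r$. In a soluble subgroup of $S_m$, consider the subgroup generated by its $r$-cycles. It is primitive on each nontrivial orbit, because an $r$-cycle cannot move a block of size at least two. A nonidentity element of a soluble primitive group moves at least half the points. So each nontrivial orbit has size between $r$ and $2r$.

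The soluble subgroup therefore contains at most $9^rm/r$ cycles of length $r$. There are at least $(m/2)^r/r$ such cycles in $S_m$. So the proportion it contains is at most $(18m^{-1/2})^r$.

Let $H\le S_n$ be soluble, and let $x\in S_n$ have prime order $r$ and move $s\le n/2$ points. Put the $s/r$ cycles of $x$ in disjoint sets of size $m=\lfloor nr/s\rfloor\ge n/s$. First conjugate $x$ by independent random permutations of these sets, and then by a random $g\in S_n$. Applying the preceding bound for each fixed $g$ gives
$$\Pr_{g\in S_n}(x^g\in H)\le\bigl(18\sqrt{s/n}\bigr)^s.$$
Restricting to $g\in A_n$ at most doubles this probability.

Given soluble $H_1,\dots,H_4$, conjugate the last three by independent random elements of $A_n$. The group $H_1$ has at most $\binom ns3^s$ elements moving exactly $s$ points. So the expected number of such elements of prime order in the intersection is at most $(Cs/n)^{s/2}$, for an absolute constant $C\ge1$. The sum of these bounds over $2\le s\le n/(2C)$ tends to $0$.

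An element of prime order moving more than $n/(2C)$ points has at least $n^{\varepsilon n}$ conjugates, for an absolute $\varepsilon>0$ and large $n$. Since $|H_i|<3^n$, the contribution of these elements also tends to $0$.

### 7.2 Bounded rank and large $q$

Constants here depend only on the rank. Let $\mathbf G\ge T$ be the adjoint algebraic group, in its adjoint representation.

By Mal'cev's theorem, $H_i\cap T$ has a triangularisable subgroup of bounded index. By Bézout's theorem, the intersection of $\mathbf G$ with a full triangular group has boundedly many components. Hence a subgroup of bounded index in $H_i\cap T$ lies in a Borel subgroup $\mathbf B_i$ of $\mathbf G$.

For large $q$, the group $T$ lies in no proper subvariety of $\mathbf G$ of bounded complexity [LP, §§2–3]. So after conjugating by elements of $T$, we may impose two dense open conditions in turn:

- $\mathbf B_2$ is opposite to $\mathbf B_1$;
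- $\mathbf B_3=\mathbf B_2^u$, where $u\in R_u(\mathbf B_1)$ has a nontrivial component at every simple root.

Then $\mathbf B_1\cap\mathbf B_2\cap\mathbf B_3$ is the centraliser of $u$ in the torus $\mathbf B_1\cap\mathbf B_2$. It is trivial, because $\mathbf G$ is adjoint. Therefore
$$|H_1\cap H_2\cap H_3|=O(|\operatorname{Out}(T)|)=O(\log q).$$

By Liebeck and Saxl [LSa], a nonidentity element of an almost simple group of Lie type over $\mathbb F_q$ fixes a proportion $O(q^{-1/2})$ of the points in any faithful primitive action. Apply this to a maximal subgroup of $TH_4$ containing $H_4$. A random $T$-conjugate of $H_4$ meets $H_1\cap H_2\cap H_3$ trivially with probability tending to $1$.

### 7.3 Classical groups of large dimension

Let $V=\mathbb F_q^n$ be the natural module, so that $q$ is now a square in the unitary case. Put $\delta=1$ in the linear case and $\delta=\frac12$ otherwise. All estimates are for $n\to\infty$, uniformly in $q$.

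For soluble $H\le\operatorname{Aut}(T)$ and $x\in\operatorname{Aut}(T)$, put $f(x)=|x^T\cap H|/|x^T|$. We show that the sum of $f(x)^3$ over elements of prime order tends to $0$, uniformly in $H$. By Hölder's inequality, any three soluble subgroups then have $T$-conjugates with trivial intersection.

**Large classes.** Let $U=O_p(H\cap T)$. The Pálfy–Wolf theorem [MW, §3] says that a completely reducible soluble subgroup of $\mathrm{GL}_n(q)$ has order at most $q^{9n/4}$. Applied to the direct sum of the composition factors of $V$, it gives $|H:U|\le q^{4n}$.

By the Bruhat decomposition, the expected order of the intersection of two random Sylow $p$-subgroups of $T$ is at most the order of the Weyl group. This order is at most $n!$. Hence
$$\sum_xf(x)^2=\mathbb E_{g\in T}|H\cap H^g|\le n!\,q^{8n}\le\Lambda:=q^{2n\log_2n}.$$
In particular, $f(x)^2\le\Lambda/|x^T|$. So the elements with $|x^T|\ge\Lambda^4$ contribute at most $\Lambda^{-1/2}$ to $\sum f(x)^3$.

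**Small classes.** We use the standard estimates for classes of elements of prime order ([LSh, §3], [Bu2, §3]). There is an absolute $\varepsilon>0$ such that:

- if $x\notin\mathrm{PGL}(V)$, then $|x^T|\ge q^{\varepsilon n^2}$;
- if $x\in\mathrm{PGL}(V)$ and its largest eigenspace over $\overline{\mathbb F}_q$ has codimension $s$, then $|x^T|\ge q^{\varepsilon ns}$, and $|x^T|\ge q^{(2\delta-o(1))ns}$ when $s=o(n)$.

So each remaining $x$ has a linear preimage of rank $s=O(\log n)$. If there is a form, this preimage is an isometry, since its fixed space has dimension greater than $n/2$. We count such maps $y$ of rank $s$ in the preimage $\widehat H\le\mathrm{GL}(V)$ of $H\cap\mathrm{PGL}(V)$.

Take a composition series $(V_i)$ of the $\widehat H$-module $V$, and let $\bar y$ be the map induced by $y$ on $\bigoplus_i V_i/V_{i-1}$. Decompose this module into summands that are permuted by $\widehat H$, each primitive for its stabiliser. By Lemma 3.3 and (1), $\bar y$ is the identity outside a set of summands of total dimension at most $4s$. So there are at most $(n+1)^{4s}q^{16s^2}$ choices for $\bar y$.

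Fix $\bar y$. Refine the series to a full flag $(F_j)$ containing each subspace $V_{i-1}+[V_i,y]$. These subspaces depend only on $\bar y$. Then $[F_j,y]\le F_{j+s}$ for all $j$, where $F_j=V$ for $j\ge n$.

Put $I=[V,y]$ and $C=C_V(y)$. For $1\le i\le s$, let $a_i$ and $b_i$ be the least indices with
$$\dim(I\cap F_{a_i})=i,\qquad \dim\bigl((F_{b_i}+C)/C\bigr)=i.$$
Then $a_i\le b_i+s$. Given these indices, there are at most $q^{\sum a_i}$ choices for $I$ and at most $q^{\sum(n+1-b_i)}$ choices for $C$. The product of these two bounds is at most $q^{s(n+s+1)}$. If there is a form, then $C=I^\perp$, so the smaller bound alone counts the pairs.

In all cases there are thus at most $n^{2s}q^{\delta s(n+s+1)}$ pairs $(I,C)$. Each pair arises from at most $q^{s^2}$ maps $y$. Altogether,
$$|x^T\cap H|\le q^{(\delta+o(1))ns},\qquad f(x)\le q^{-(\delta-o(1))ns}.$$

Counting by $(I,C)$ also shows that there are at most $q^{2\delta ns+s^2}$ elements $x$ with a given value of $s$. So the small classes contribute at most
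$$\sum_{s\ge1}q^{-(\delta-o(1))ns},$$
which tends to $0$. This proves Theorem B. ∎
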